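\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Base change of Arthur packets]{Base change and twisted character identities for archimedean Arthur packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\G}{\mathbf G}
\newcommand{\hG}{\widehat{\mathbf G}}
\newcommand{\hth}{\widehat\theta}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Hom}{Hom}
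\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Trans}{Trans}

\begin{document}

\begin{abstract}
We prove that the stable character of any Arthur packet of any real reductive
group, composed with the norm map, is a combination of the twisted characters
of the corresponding complex Arthur packet, with the coefficients predicted by
endoscopy. More generally, the Arthur packets of a complex reductive group
satisfy the identities of twisted endoscopy for every automorphism of finite
order that preserves a pinning. The proof rests on a rigidity property of
Soergel's description of the Harish-Chandra modules of a complex group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to prove the twisted character identities
conjectured by Arthur \cite{Ar89} for the packets of an arbitrary complex
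reductive group. For twisted $\GL(N,\C)$ these are the identities from which
Bergeron and Clozel \cite{BC} deduce their comparison of exponents. The main
new case is the twist by complex conjugation. It gives the base change, from
$\R$ to $\C$, of the Arthur packets of all real groups.

Let $G$ be a connected quasi-split reductive group over $\R$ and let $\sigma$
be the complex conjugation of $G(\C)$. The norm $\cN g$ of a strongly
$\sigma$-regular element $g\in G(\C)$ is the stable class of $G(\R)$ defined by
$g\sigma(g)$, see \cite{Ko}. Consider an Arthur parameter
$$\psi:W_\R\times\SL(2,\C)\longrightarrow{}^LG .$$
Adams, Barbasch and Vogan \cite{ABV} attach to it a packet $\prod(\psi)$ of
representations of $G(\R)$ and a stable virtual character
\begin{equation}\label{eta}
\eta_\psi=\sum_{\pi\in\prod(\psi)}(-1)^{d(\pi)-d(\psi)}\dim Q_\psi(\pi)\,\Theta_\pi .
\end{equation}
Here $d(\pi)$ and $d(\psi)$ are dimensions of orbits, and $Q_\psi(\pi)$ is a
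representation of the component group of the centralizer of $\psi$. We recall
the definitions in \S\ref{S2}. These packets are now known to be unitary
\cite{AIMV}.

The restriction $\psi_\C$ of $\psi$ to $\C^*\times\SL(2,\C)$ is an Arthur
parameter of the complex group $G(\C)$. Suppose that $\Pi\in\prod(\psi_\C)$ is
$\sigma$-stable. The choice of the extension $\psi$ of $\psi_\C$ then defines an
involution $\iota_\psi$ of $Q_{\psi_\C}(\Pi)$, see \S\ref{iota}. We write
$\Theta_{\Pi,\sigma}$ for the twisted character of $\Pi$, normalized by the
Whittaker model of its standard module.

\begin{thm}\label{main}
For every $G$, every $\psi$ and every strongly $\sigma$-regular $g\in G(\C)$,
$$\eta_\psi(\cN g)=\sum_{\substack{\Pi\in\prod(\psi_\C)\\ \Pi\circ\sigma\cong\Pi}}
(-1)^{d(\Pi)-d(\psi_\C)}\,
\tr\big(\iota_\psi\mid Q_{\psi_\C}(\Pi)\big)\,\Theta_{\Pi,\sigma}(g).$$
\end{thm}

The theorem computes $\eta_\psi$ on the identity component of every Cartan
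subgroup of every inner form of $G$. For the real forms whose Cartan subgroups
are connected, it therefore characterizes $\eta_\psi$ by twisted characters, in
the way Arthur characterizes the packets of classical groups
(\S\ref{inner}).

Theorem \ref{main} is a special case of Theorem \ref{general}, which allows any
automorphism of finite order preserving a pinning. That theorem also contains
the transfers from $F_4(\C)$ to twisted $E_6(\C)$ and from $G_2(\C)$ to
$D_4(\C)$ twisted by triality.

For tempered $\psi$, Theorem \ref{main} is due to Clozel \cite{Cl}, up to a
sign which we determine in \S\ref{S6}. Johnson \cite{Jo} proved base change for
cohomological packets. For classical groups, the identities with twisted
$\GL(N)$ are Arthur's definition of the stable characters \cite{Ar13}. They
were compared with the local constructions by M{\oe}glin and Renard \cite{MR}
for complex groups, by Adams, Arancibia and Mezo \cite{AAM} for real symplectic
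and orthogonal groups, and by Arancibia and Mezo \cite{AM} for unitary groups.
The last work contains Theorem \ref{main} for $G=\mathrm U(N)$. The twisted
identities are Problem D$'$ in the introduction of \cite{AAM}, and Christie and
Mezo \cite{CM} have developed their sheaf-theoretic side in general.

As in \cite{ABV} and \cite{AAM}, the last step of the proof is a Lefschetz
formula on the space of parameters. To use it, one has to know that twisted
irreducible characters are dual to twisted intersection complexes, with the
correct signs. For $\GL(N)$ this is obtained in \cite{AAM,AM} by explicit
computations in the Hecke modules of Lusztig and Vogan \cite{LV}. We prove it
for all complex groups (Theorem \ref{mult}) without such computations. The
point is that Soergel's equivalence between Harish-Chandra modules and sheaves
is so rigid that it must commute with every automorphism. Singular and
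non-integral infinitesimal characters need no separate treatment.

Two limits should be stated. We do not treat twisted real groups that are not
complex, so Problem D$'$ is not settled here in full. Moreover, the transfer in
Theorem \ref{general} is defined by its effect on standard characters. We turn
it into an identity of functions for stable base change and for holomorphic
automorphisms, but we do not compute transfer factors for the other endoscopic
data.

\section{Recollections on geometric parameters}\label{S2}

\subsection{}\label{XH}
Let $H$ be a connected quasi-split reductive group over $\R$, and let
${}^LH=\widehat H\rtimes\mathrm{Gal}(\C/\R)$. For a semisimple element
$\lambda\in\widehat{\mathfrak h}$, let $\n(\lambda)$ be the sum of the
eigenspaces of $\mathrm{ad}\,\lambda$ for the positive integer eigenvalues. The
affine space $\Lambda=\lambda+\n(\lambda)$ is the \emph{flat} of $\lambda$. Its
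stabilizer is a connected group whose Levi factor is the centralizer of
$\lambda$. A \emph{geometric parameter} is a pair $(y,\Lambda)$ with
$$y\in{}^LH-\widehat H,\qquad y^2=\exp(2i\pi\lambda).$$
These pairs form a disjoint union $X_H$ of smooth varieties, and $\widehat H$
has finitely many orbits on each of them. A Langlands parameter $\varphi$, with
$\varphi(z)=z^\lambda\bar z^{\lambda'}$ on $\C^*$, defines the point
$(\exp(i\pi\lambda)\varphi(j),\Lambda)$. This identifies the classes of
Langlands parameters with the orbits in $X_H$ \cite[Ch.~6]{ABV}.

For an orbit $S$, or for the corresponding parameter $\varphi$, we denote by
$\Theta^\st_S=\Theta^\st_\varphi$ the sum of the characters of the standard
representations of $H(\R)$ whose Langlands quotients form the $L$-packet of
$\varphi$. These sums are a basis of the space of stable virtual characters
\cite[Ch.~18]{ABV}.

\subsection{Morse groups}\label{morse}
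Let $\psi$ be an Arthur parameter of $H$. Its associated Langlands parameter
defines a point $p\in X_H$, whose orbit $S_\psi$ has dimension $d(\psi)$. Fix a
non-degenerate invariant bilinear form on $\widehat{\mathfrak h}$. It identifies
the nilpotent element
$d\psi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ with a vector
$\nu_\psi$ conormal to $S_\psi$ at $p$. The orbit of $\nu_\psi$ is open in the
conormal bundle of $S_\psi$ \cite[Prop.~22.9]{ABV}. In particular $\nu_\psi$ is
non-degenerate in the sense of stratified Morse theory.

Let $D$ be a small closed ball around $p$ in a slice normal to $S_\psi$. Let $f$
be a holomorphic function on the slice with $f(p)=0$ and $df_p=\nu_\psi$, and
put $\ell=D\cap f^{-1}(\varepsilon)$ for a small $\varepsilon>0$. The
\emph{Morse groups} of an equivariant constructible complex $E$ are
$$Q^i_\psi(E)=H^i(D,\ell;E).$$
If $E$ is perverse, they vanish for $i\neq-d(\psi)$.

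An irreducible representation $\pi$ of $H(\R)$ corresponds to a simple
equivariant perverse sheaf on $X_H$. We write $d(\pi)$ for the dimension of its
support and $Q_\psi(\pi)$ for its Morse group. The packet $\prod(\psi)$ is the
set of $\pi$ with $Q_\psi(\pi)\neq0$, and $\eta_\psi$ is defined by
\eqref{eta}.

For an $\widehat H$-invariant function $F$ on $X_H$ put
$$\m_\psi(F)=F(p)-\int_\ell F\,d\chi,$$
the integral being taken with respect to the Euler characteristic. If $F$ is
the Euler characteristic of the stalks of $E$, then $\m_\psi(F)$ is the Euler
characteristic of $Q^\bullet_\psi(E)$. The duality theorem
\cite[Thm.~1.24]{ABV} therefore allows us to rewrite \eqref{eta} in the basis
of standard characters, see \cite[Ch.~19 and 22]{ABV}:
\begin{equation}\label{etast}
\eta_\psi=\sum_S\m_\psi(1_S)\,\Theta^\st_S .
\end{equation}
Only the orbits whose closure contains $p$ contribute.

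\section{Twisted characters of a complex group}\label{S3}

\subsection{}\label{block}
Let $\G$ be a connected complex reductive group, regarded as a real group by
restriction of scalars. Its dual $\hG$ is the product of two copies of the
complex dual group. Let $X$ be a connected component of $X_\G$. Then
$$X\cong\hG\times^L(L/P\times L/P'),$$
where $L$ is a connected reductive group, whose roots are the integral roots,
and $P$, $P'$ are parabolic subgroups of $L$. Hence the stabilizers in $\hG$ of
the points of $X$ are connected, and the orbit closures have the singularities
of Schubert varieties.

We denote the orbits in $X$ by $x,y,z$, and write $z\le x$ if $z$ lies in the
closure of $x$. Each orbit $x$ carries a single standard representation $M_x$.
It is a principal series, and it has a unique irreducible quotient $\pi_x$. Let
$\IC_x$ be the intersection complex of the closure of $x$, shifted so that its
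restriction to $x$ is the constant sheaf \emph{in degree $0$}. Its restrictions
and corestrictions to the orbits have cohomology in even degrees only. The
Kazhdan--Lusztig theorem takes the form \cite[Cor.~1.25]{ABV}
\begin{equation}\label{KL}
[M_x:\pi_y]=\dim H^\bullet(\IC_y)_p\qquad(p\in x).
\end{equation}

Let $o$ be the open orbit. Then $\IC_o$ is the constant sheaf $\C_X$. By
\eqref{KL}, $M_o=\pi_o$ is irreducible and occurs exactly once in each $M_x$.
The space of continuous Whittaker functionals is an exact functor of the
representation, and it has dimension $1$ on a principal series \cite{CHM}. So
the Whittaker functional of $M_x$ comes from its constituent $\pi_o$, and
$\pi_o$ is the only generic representation among the $\pi_x$.

\subsection{Normalizations}\label{norm}
Let $\theta$ be an automorphism of finite order of the real algebraic group
$\G$, preserving a pinning defined over $\R$. It may be holomorphic or not. We
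fix a $\theta$-stable maximal compact subgroup, and we use the $\theta$-stable
Whittaker datum defined by the pinning. Let $\hth$ be the dual automorphism of
${}^L\G$, normalized so that $\pi_x\circ\theta\cong\pi_{\hth x}$. The group
$\hG\rtimes\langle\hth\rangle$ acts on $X_\G$. We assume that it preserves $X$.

Let $x$ be a $\hth$-stable orbit. Since $\End(M_x)=\C$, there is a unique
operator $A_x$ on $M_x$ which fixes the Whittaker functional and satisfies
$$A_xM_x(g)=M_x(\theta g)A_x .$$
It induces an operator on $\pi_x$. We denote by $\Theta_{M_x,\theta}$ and
$\Theta_{\pi_x,\theta}$ the resulting twisted characters, so that for instance
$\Theta_{M_x,\theta}(g)=\tr(M_x(g)A_x)$. This is Arthur's normalization
\cite[\S2.2]{Ar13}.

On the dual side, $\IC_x$ has a unique
$\hG\rtimes\langle\hth\rangle$-equivariant structure that extends the trivial
one on the constant sheaf of $x$. We always use this structure.

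\begin{thm}\label{mult}
Let $p$ be a point of a $\hth$-stable orbit $x$, and let $s\in\hG\,\hth$ be an
element that fixes $p$. Then
$$\Theta_{M_x,\theta}=\sum_{y=\hth y}
\tr\big(s\mid H^\bullet(\IC_y)_p\big)\,\Theta_{\pi_y,\theta}.$$
\end{thm}

\section{Proof of Theorem \ref{mult}}\label{S4}

\subsection{Two additive categories}\label{cats}
Let $\lambda\in\mathrm{Lie}\,\hG$ represent the infinitesimal character attached
to $X$. The centre of the enveloping algebra of $\G$ is the algebra of invariant
polynomials on $\mathrm{Lie}\,\hG$. Let $\cZ$ be its completion at $\lambda$.

Consider the Harish-Chandra modules of finite length whose constituents are
among the $\pi_x$. The algebra $\cZ$ acts on them, and each $\pi_x$ has a
projective cover $P_x$ among the pro-objects of this category. Let $\cP$ be the
category of finite direct sums of the $P_x$.

Let $\cS$ be the category of finite direct sums of the $\IC_x$, with morphisms
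$$\Hom_\cS(E,F)=\prod_k\Hom_{D_{\hG}(X)}(E,F[k]).$$
Thus shifts are ignored in $\cS$. The map $(y,\Lambda)\mapsto\Lambda$ of
\S\ref{XH} sends $X$ to the orbit of the flat of $\lambda$. The equivariant
cohomology of this orbit is the algebra of invariant polynomials on the Lie
algebra of the centralizer of $\lambda$. The map $h\mapsto h(\lambda+\cdot)$
identifies $\cZ$ with its completion, and in this way $\cS$ becomes a
$\cZ$-linear category. The construction involves no choice, so it commutes with
$\hth$.

We use the following result, which does not involve $\theta$.

\begin{thm}[Soergel]\label{soergel}
\begin{enumerate}
\item There is a $\cZ$-linear equivalence $\Phi:\cP\to\cS$ such that
$\Phi(P_x)\cong\IC_x$ for all $x$.
\item The functor $\mathbb H=\Hom_\cS(\C_X,-)$, from $\cS$ to $\cZ$-modules, is
fully faithful.
\end{enumerate}
\end{thm}

This is the case of complex groups of Soergel's conjecture \cite{So01}. Since
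the $\cZ$-linearity matters to us, we recall where it comes from. Soergel's
functor $\mathbb V$, which can be realized as the Kostant--Whittaker reduction
\cite{BF}, is a $\cZ$-linear functor with values in $\cZ$-modules. It is fully
faithful on $\cP$, and its image is the category of completed singular Soergel
bimodules attached to $(L,P,P')$. See \cite{So92}, and \cite{Vu} for arbitrary
infinitesimal characters. The functor $\mathbb H$ identifies $\cS$ with the same
category of $\cZ$-modules \cite{So01}, and $\Phi=\mathbb H^{-1}\mathbb V$. The
labels agree because $\mathbb V(P_x)$ and $\mathbb H(\IC_x)$ have the same
support in $\mathrm{Spec}\,\cZ$. It is the union, over $z\le x$, of the
branches obtained by deforming the continuous parameter of $M_z$.

Let $\alpha$ be the autoequivalence $P\mapsto P\circ\theta$ of $\cP$, and let
$\alpha'$ be the autoequivalence $\hth_*$ of $\cS$.

\begin{lem}\label{rigid}
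The functors $\Phi\alpha$ and $\alpha'\Phi$ are isomorphic.
\end{lem}

\begin{proof}
An element $h\in\cZ$ acts on $\alpha(P)$ as $h\circ\hth$ acts on $P$, because
the Harish-Chandra isomorphism is compatible with pinned automorphisms. By
\S\ref{cats}, it acts on $\alpha'(E)$ as $h\circ\hth$ acts on $E$. Hence
$$\beta=\alpha'^{-1}\Phi\alpha\Phi^{-1}$$
is a $\cZ$-\emph{linear} autoequivalence of $\cS$. The open orbit is
$\hth$-stable, so we can choose an isomorphism $\beta(\C_X)\cong\C_X$. We get
isomorphisms of $\cZ$-modules
$$\mathbb H(\beta E)\cong\Hom_\cS(\beta\C_X,\beta E)\cong\Hom_\cS(\C_X,E)=\mathbb H(E),$$
natural in $E$. As $\mathbb H$ is fully faithful, they come from a natural
isomorphism $\beta E\cong E$.
\end{proof}

\subsection{}\label{Eyx}
We next recover the standard modules from $\cP$, and the stalks from $\cS$, by
one and the same construction. Let $E_\cP(y,x)$ be the quotient of
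$\Hom(P_y,P_x)$ by the subspace spanned by
\begin{enumerate}
\item[(a)] the morphisms that factor through some $P_z$ with $z<x$;
\item[(b)] the morphisms $r\circ f$, with $r$ in the radical of $\End(P_x)$.
\end{enumerate}
Define the quotient $E_\cS(y,x)$ of $\Hom_\cS(\IC_y,\IC_x)$ in the same way.
The functor $\Phi$ identifies these two spaces.

\begin{lem}\label{stalk}
Taking the stalk at a point $p\in x$ gives an isomorphism
$$E_\cS(y,x)\cong H^\bullet(\IC_y)_p^* .$$
\end{lem}

\begin{proof}
This is the usual parity argument, see \cite[\S2]{JMW}. Let $E,F\in\cS$. Let
$V\subset X$ be an invariant open set and let $i:z\to V$ be an orbit closed in
$V$. The stabilizers are connected, so the equivariant cohomology of $z$ is
even, and $i^*E$ and $i^!F$ are sums of even shifts of the constant sheaf. By
induction on the number of orbits in $V$, the groups
$\Hom^\bullet_V(E,F)$ are even and the sequence
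$$0\to\Hom^\bullet_z(i^*E,i^!F)\to\Hom^\bullet_V(E,F)\to\Hom^\bullet_{V-z}(E,F)\to0$$
is exact. Thus every morphism on $V-z$ extends to $V$. A morphism on $V$ that
vanishes on $V-z$ factors through $i_*i^*E$, which is a sum of shifts of the
restriction of $\IC_z$ to $V$.

Let $U$ be the open set obtained by removing from $X$, one at a time, the orbits
$z<x$. It follows that the restriction map
$$\Hom_\cS(\IC_y,\IC_x)\to\prod_k\Hom^k_U(\IC_y,\IC_x)$$
is surjective. Its kernel is spanned by the morphisms of type (a). Indeed,
suppose that a morphism on $V$ factors, on $V-z$, through a sum of complexes
$\IC_{z'}$ with $z'<x$. Extend both factors to $V$ and subtract their
composite. The difference factors through a sum of copies of $\IC_z$, and we
conclude by induction.

On $U$, the complex $\IC_x$ is the constant sheaf of the closed orbit $x$. Let
$R$ be the completed equivariant cohomology ring of $x$. The target of the
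restriction map is then a free $R$-module, whose quotient by the maximal ideal
of $R$ is $H^\bullet(\IC_y)_p^*$. The case $y=x$ shows that $\End_\cS(\IC_x)\to R$
is a surjection of local rings. So dividing by the morphisms of type (b) amounts
to dividing by the maximal ideal of $R$.
\end{proof}

\begin{lem}\label{standard}
There is a surjection $q_x:P_x\to M_x$, and it induces isomorphisms
$$E_\cP(y,x)\cong\Hom(P_y,M_x)$$
for all $y$. Its kernel is the sum of the images of the morphisms $P_z\to P_x$
with $z<x$ and of the images of the radical of $\End(P_x)$.
\end{lem}

\begin{proof}
Lift the projection $P_x\to\pi_x$ to a map $q_x:P_x\to M_x$. It is surjective
because $M_x$ has a unique maximal submodule. By \eqref{KL}, $M_x$ contains no
$\pi_z$ with $z<x$, and its maximal submodule does not contain $\pi_x$. So
composition with $q_x$ kills the morphisms of types (a) and (b). Since $P_y$ is
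projective, we obtain a surjection $E_\cP(y,x)\to\Hom(P_y,M_x)$. The two spaces
have the same dimension by Lemma \ref{stalk} and \eqref{KL}. The description of
the kernel follows, since this holds for every $y$.
\end{proof}

\subsection{End of the proof}
For each $\hth$-stable orbit $x$, the equivariant structure of \S\ref{norm} is
an isomorphism $\IC_x\to\alpha'(\IC_x)$. By Lemma \ref{rigid} it corresponds to
an isomorphism $u_x:P_x\to P_x\circ\theta$. The kernel of $q_x$ has the
intrinsic description given in Lemma \ref{standard}, so $u_x$ induces an
intertwining operator $A'_x$ on $M_x$, and hence one on $\pi_x$. Let $\Theta'$
denote the twisted characters formed with these operators.

For $\hth$-stable $x$ and $y$, let $t(x,y)$ be the trace of the operator
$$T:f\longmapsto A'_x\,f\,u_y^{-1}\qquad\text{on }\Hom(P_y,M_x).$$
We claim that
\begin{equation}\label{primed}
\Theta'_{M_x,\theta}=\sum_{y=\hth y}t(x,y)\,\Theta'_{\pi_y,\theta}.
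\end{equation}
Choose a maximal chain of $A'_x$-stable submodules of $M_x$. Both sides of
\eqref{primed} are additive along the chain. There are two kinds of successive
quotients. Some are sums of irreducible modules none of which is
$\theta$-stable; they contribute $0$ to both sides. The others are irreducible,
say $\pi_y$, with $A'_x$ acting by $cA'_y$ for some scalar $c$. Such a quotient
contributes $c\,\Theta'_{\pi_y,\theta}$ to both sides, because $T$ acts by $c$
on the line $\Hom(P_y,\pi_y)$. This proves \eqref{primed}.

By Lemmas \ref{rigid} and \ref{standard}, $T$ is the operator induced on
$E_\cS(y,x)$ by the action of $\hth^{\pm1}$ on $\Hom_\cS(\IC_y,\IC_x)$. The
connected group $\hG$ acts trivially on this space, so we may replace $\hth$ by
$s$. The element $s$ acts trivially on the stalk of $\IC_x$ at $p$. By Lemma
\ref{stalk}, $T$ is therefore the transpose of the action of $s^{\pm1}$ on
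$H^\bullet(\IC_y)_p$. The sign of the exponent does not affect the trace, since
this action has finite order and is defined over $\mathbf Q$. Thus
$$t(x,y)=\tr\big(s\mid H^\bullet(\IC_y)_p\big).$$

It remains to compare $A'_x$ with $A_x$. We have $t(x,o)=1$, because $\IC_o$ is
the constant sheaf. This says that $A'_x$ induces $A'_o$ on the constituent
$\pi_o$ of $M_x$. By \S\ref{block}, the scalar $c$ by which $A'_x$ acts on the
Whittaker functional of $M_x$ is then independent of $x$. Hence $A'_x=cA_x$ for
all $x$, and dividing \eqref{primed} by $c$ gives the theorem. \qed

\section{Twisted transfer of Arthur packets}\label{S5}

\subsection{}\label{datum}
We keep the pair $(\G,\theta)$ of \S\ref{S3}. By an \emph{endoscopic datum} we
mean an element of finite order $s\in\hG\,\hth$, a quasi-split real group $H$,
and an $L$-embedding $\xi:{}^LH\to{}^L\G$ such that the image of $\xi$ commutes
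with $s$ and $\xi(\widehat H)$ is the connected centralizer of $s$ in $\hG$. We
take the invariant form on $\mathrm{Lie}\,\hG$ to be $\hth$-invariant, and we
use its restriction on $\widehat{\mathfrak h}$.

The embedding induces a map $\xi:X_H\to X_\G$ whose image is fixed by $s$. So an
orbit $S\subset X_H$ is sent into a $\hth$-stable orbit $x(S)$. The
\emph{transfer} of stable virtual characters is the linear map given by
\begin{equation}\label{trans}
\Trans(\Theta^\st_S)=\Theta_{M_{x(S)},\theta}.
\end{equation}

Let $\psi_H$ be an Arthur parameter of $H$, and put $\psi=\xi\circ\psi_H$. The
centralizer of $\psi$ in $\hG\rtimes\langle\hth\rangle$ contains $s$ and fixes
the covector $\nu_\psi$. If $\pi$ is $\theta$-stable, this centralizer acts on
$Q_\psi(\pi)$, through its group of components, by means of the equivariant
structure of \S\ref{norm}.

\begin{thm}\label{general}
For every endoscopic datum and every Arthur parameter $\psi_H$,
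$$\Trans(\eta_{\psi_H})=
\sum_{\substack{\pi\in\prod(\psi)\\ \pi\circ\theta\cong\pi}}
(-1)^{d(\pi)-d(\psi)}\tr\big(s\mid Q_\psi(\pi)\big)\,\Theta_{\pi,\theta}.$$
\end{thm}

\begin{proof}
Let $p_H$ and $p=\xi(p_H)$ be the points attached to $\psi_H$ and $\psi$, and
let $X$ be the component of $p$. For a $\hth$-stable orbit $y\subset X$, put
$$F_y(q)=\tr\big(s\mid H^\bullet(\IC_y)_{\xi(q)}\big)\qquad(q\in X_H).$$
This function is $\widehat H$-invariant. By \eqref{etast}, \eqref{trans} and
Theorem \ref{mult},
\begin{equation}\label{step}
\Trans(\eta_{\psi_H})
=\sum_S\m_{\psi_H}(1_S)\sum_{y=\hth y}F_y(S)\,\Theta_{\pi_y,\theta}
=\sum_{y=\hth y}\m_{\psi_H}(F_y)\,\Theta_{\pi_y,\theta}.
\end{equation}
The coefficients are computed by the fixed point formula
\cite[Thm.~25.8]{ABV}, whose proof in our situation is as follows.

Write $p=(\gamma,\Lambda)$, and let $\mathfrak z(\cdot)$ denote the Lie algebra
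of a stabilizer in $\hG$. The projection to the conjugacy class of $\gamma$
gives an exact sequence
$$0\to\mathfrak z(\gamma^2)/\mathfrak z(\Lambda)\to T_pX\to
\mathrm{Lie}\,\hG/\mathfrak z(\gamma)\to0 .$$
Taking $s$-invariants gives the analogous sequence for $T_{p_H}X_H$. So $\xi$
identifies a neighbourhood of $p_H$ with a neighbourhood of $p$ in the fixed
locus $X^s$. In the same way $(T_pS_\psi)^s=T_{p_H}S_{\psi_H}$.

Since $s$ has finite order and fixes $\nu_\psi$, we can choose the ball $D$ of
\S\ref{morse} to be $s$-stable and the function $f$ to be $s$-invariant. Then
$D^s$ is a ball in a slice normal to $S_{\psi_H}$, and the restriction of $f$ to
it has differential $\nu_{\psi_H}$. So $(D^s,\ell^s)$ is a pair that defines
$\m_{\psi_H}$. Now apply the Lefschetz formula to $s$ acting on $D$ and on
$\ell$; it follows at once from an invariant triangulation compatible with the
orbits. The stalks of $\IC_y$ being even, we get
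$$\sum_i(-1)^i\tr\big(s\mid Q^i_\psi(\IC_y)\big)
=F_y(p_H)-\int_{\ell^s}F_y\,d\chi=\m_{\psi_H}(F_y).$$
Finally $\IC_y[d(\pi_y)]$ is perverse. Hence $Q^i_\psi(\IC_y)$ is
$Q_\psi(\pi_y)$ for $i=d(\pi_y)-d(\psi)$ and vanishes otherwise. Substituting in
\eqref{step} gives the theorem.
\end{proof}

\medskip
\noindent
{\it Example.} Suppose that $\theta$ is holomorphic. Then $H$ is a complex
group. If $T$ is the torus of the pinning, a maximal torus of $H$ is
$T_H=T/(1-\theta)T$, and its Weyl group $W_H$ is contained in $W^\theta$. Let
$\mathrm N:T\to T_H$ be the projection. With determinants taken over $\R$, put
$$\Delta_\theta(t)=|\det(1-\Ad(t)\theta\mid\mathfrak g/\mathfrak t)|^{1/2},\qquad
\Delta_H(u)=|\det(1-\Ad(u)\mid\mathfrak h/\mathfrak t_H)|^{1/2}.$$
Let $S$ correspond to the character $\chi_H$ of $T_H$. Then $M_{x(S)}$ is induced
from a dominant $W^\theta$-conjugate of $\chi_H\circ\mathrm N$. The natural
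action of $\theta$ on the induced space fixes the Jacquet integral, so it is the
operator of \S\ref{norm}. Its twisted character at $t\in T$ is
$\Delta_\theta(t)^{-1}\sum_{w\in W^\theta}\chi_H(w\mathrm Nt)$, see \cite{Bo} or
\cite[\S3]{BC}. The left-hand side of Theorem \ref{general} is therefore the
function
$$t\longmapsto\sum_{w\in W_H\backslash W^\theta}
\frac{\Delta_H(w\mathrm Nt)}{\Delta_\theta(t)}\;\eta_{\psi_H}(w\mathrm Nt).$$
For $\GL(N,\C)$ the theorem is the identity used in \cite{BC}, here obtained
locally for the packets of \cite{ABV}. It applies equally to the outer
automorphisms in types $D_n$ and $E_6$, including triality.

\section{Base change of standard characters}\label{S6}

\subsection{}\label{known}
We return to the notation of the introduction, with $\G(\R)=G(\C)$ and
$\theta=\sigma$. For a Langlands parameter $\varphi$ of $G$, let $M(\varphi_\C)$
be the standard representation of $G(\C)$ attached to its restriction to
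$\C^*$. We use the following known facts.

\begin{enumerate}
\item If $\varphi$ is tempered, then
$\Theta^\st_\varphi\circ\cN=\pm\Theta_{M(\varphi_\C),\sigma}$. This is the main
theorem of \cite{Cl}.

\item Let $P$ be a parabolic subgroup defined over $\R$, with Levi factor $M$.
Suppose that a stable character $\Theta$ of $M(\R)$ and a twisted character
$\Theta_{\tau,\sigma}$ of $M(\C)$ satisfy $\Theta\circ\cN=\Theta_{\tau,\sigma}$.
Then $(\ind\Theta)\circ\cN$ is the twisted character of $\ind\tau$, for the
induced intertwining operator. This follows from the formulas for induced
characters, see \cite{Cl,Bo}.

\item The Whittaker functionals of $\ind\tau$ correspond bijectively to those
of $\tau$, by the Jacquet integral over the open Bruhat cell
\cite[Ch.~15]{Wa}. The cell has a representative in $G(\R)$, so in the
situation of (2) the bijection commutes with the intertwining operators.

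\item Fix a Whittaker datum of $G(\R)$, and let $w$ be the linear form on
virtual characters given by the dimension of the space of Whittaker
functionals. Then $w(\Theta^\st_\varphi)=1$ for all $\varphi$. Indeed a tempered
$L$-packet has exactly one generic member \cite{Sh}, and $w$ is preserved by
parabolic induction.
\end{enumerate}

The general twisted identities of Mezo \cite{Me} also hold up to a scalar, which
is determined for classical groups in \cite{AGIKMS}. We need it for all groups.

\begin{prop}\label{sign}
For every Langlands parameter $\varphi$ of $G$, and for every $\sigma$-stable
Whittaker datum of $G(\C)$,
$$\Theta^\st_\varphi\circ\cN=\Theta_{M(\varphi_\C),\sigma}.$$
\end{prop}

\begin{proof}
The Langlands data of $\varphi$ and of $\varphi_\C$ involve the same parabolic
subgroup. So (1) and (2) give the identity up to a sign $\varepsilon(\varphi)$.
Let $\widetilde w$ be the linear form on twisted characters of $G(\C)$ given by
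the trace of the intertwining operator on the space of Whittaker functionals.
It is well defined, since this functor is exact and twisted irreducible
characters are linearly independent. By the normalization of \S\ref{norm},
$$\varepsilon(\varphi)=\widetilde w(\Theta^\st_\varphi\circ\cN).$$

We prove that $\varepsilon(\varphi)=1$ by induction on the dimension of $G$. This
is clear if $G$ is a torus. If $\varphi$ is not discrete, $\Theta^\st_\varphi$
is induced from a stable standard character of a proper Levi subgroup. Then
$\varepsilon(\varphi)=1$ by (2), (3) and the induction hypothesis.

Suppose now that $\varphi$ is discrete and that $G$ is not a torus. On the
elliptic torus $T(\R)$, the character $\Theta^\st_\varphi$ is given up to sign
by Weyl's formula for a character $\chi$ of $T(\R)$. The restriction of $\chi$ to
the maximal compact subgroup of $T(\R)$ extends to an algebraic character of
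$T$. So $\chi$ is the product of an algebraic character and of the restriction
of a quasi-character $\omega$ of $G(\R)$, where $\omega$ is a product of complex
powers of absolute values of rational characters. Consequently there is an
irreducible algebraic representation $F$ of $G$ such that the stable character
$\Theta=\omega\,\Theta_F$ equals $\pm\Theta^\st_\varphi$ on the elliptic regular
set.

Expand $\Theta$ in the basis of \S\ref{XH}. Properly induced characters vanish
on the elliptic regular set, and the stable discrete characters are linearly
independent on it. Hence
$$\Theta=\pm\Theta^\st_\varphi+
\sum_{\varphi'\text{ not discrete}}c(\varphi')\,\Theta^\st_{\varphi'} .$$
The function $\Theta\circ\cN$ is the twisted character of the finite-dimensional
representation $F\otimes(F\circ\sigma)\otimes(\omega\circ\cN)$ of $G(\C)$, for
the operator that exchanges the first two factors. Finite-dimensional
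representations are not generic, so $w(\Theta)=0$ and
$\widetilde w(\Theta\circ\cN)=0$. By (4) and the case already treated, these
equations read
$$\pm1+\sum_{\varphi'}c(\varphi')=0\qquad\text{and}\qquad
\pm\varepsilon(\varphi)+\sum_{\varphi'}c(\varphi')=0,$$
with the same sign in both. Therefore $\varepsilon(\varphi)=1$.
\end{proof}

\section{Base change of Arthur packets}\label{S7}

\subsection{Proof of Theorem \ref{main}}\label{iota}
Write $\hG=\widehat G\times\widehat G$. The non-trivial element of the Galois
group acts by its action on $\widehat G$ followed by the exchange of the two
factors. The automorphism $\hth$ dual to $\sigma$ is the exchange alone. The
element $s=\hth$, the group $H=G$ and the diagonal embedding $\xi$ form an
endoscopic datum. For a parameter $\varphi$ of $G$, the parameter
$\xi\circ\varphi$ of $\G$ is the parameter $\varphi_\C$ of the complex group, and
likewise for Arthur parameters. We define $\iota_\psi$ to be the action of $s$
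on
$$Q_{\psi_\C}(\Pi)=Q_{\xi\circ\psi}(\Pi).$$

Proposition \ref{sign} says that $\Trans(\Theta)=\Theta\circ\cN$ when $\Theta$
belongs to the basis of stable standard characters. So this holds for every
stable virtual character, and Theorem \ref{main} is Theorem \ref{general} for
this datum. \qed

\subsection{Change of extension}
The other Arthur parameters of $G$ with restriction $\psi_\C$ are the $\psi_a$
defined by $\psi_a(j)=a\,\psi(j)$. Here $a$ belongs to the centralizer
$S_{\psi_\C}$ of $\psi_\C$ in $\widehat G$ and satisfies $a\cdot J(a)=1$, where
$J=\Ad\psi(j)$. The element $(a,1)\in\hG$ conjugates $\xi\circ\psi$ into
$\xi\circ\psi_a$, and
$$(a,1)^{-1}\,s\,(a,1)=(a^{-1},J(a^{-1}))\,s .$$
The map $b\mapsto(b,J(b))$ identifies $S_{\psi_\C}$ with the centralizer of
$\xi\circ\psi$. We therefore obtain
$$\eta_{\psi_a}\circ\cN=\sum_{\Pi}(-1)^{d(\Pi)-d(\psi_\C)}
\tr\big(a^{-1}\iota_\psi\mid Q_{\psi_\C}(\Pi)\big)\,\Theta_{\Pi,\sigma}.$$
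Thus the real packets lying over a given complex packet are obtained from it by
a finite Fourier transform on the twisted component group.

\subsection{Inner forms}\label{inner}
Let $G'$ be an inner form of $G$. Up to the Kottwitz sign of $G'$, the stable
character attached to $\psi$ on $G'(\R)$ takes the same values as $\eta_\psi$ on
stably conjugate elements \cite[Ch.~18 and 22]{ABV}. A strongly regular element
in the identity component of a Cartan subgroup of $G'(\R)$ is stably conjugate
to a square $u^2=\cN u$, with $u\in G(\R)$. So Theorem \ref{main} computes the
stable character at every such element. If the Cartan subgroups of $G'(\R)$ are
connected, it determines the stable character completely. This is the case for
$\mathrm U(p,q)$, $\mathrm{Sp}(p,q)$, $\mathrm{SO}^*(2n)$, $F_{4(-20)}$ and
$E_{6(-26)}$.

\subsection{Exponents}
Following \cite{BC}, we can finally express the theorem in terms of
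$\n$-homology. Let $B=TU$ be a Borel subgroup of $G$ defined over $\R$, and let
$\n$ be the complexified Lie algebra of $U(\R)$. That of $U(\C)$ is $\n\oplus\n$,
and $\sigma$ exchanges the two factors. Let $a(\pi)$ be the coefficient of
$\Theta_\pi$ in \eqref{eta}, and let $b(\Pi)$ be the coefficient of
$\Theta_{\Pi,\sigma}$ in Theorem \ref{main}. Homology is taken on
Harish-Chandra modules.

\begin{cor}
For every $t$ in the identity component of $T(\R)$,
\begin{multline*}
\sum_{\pi\in\prod(\psi)}a(\pi)\sum_q(-1)^q\tr\big(t^2\mid H_q(\n,\pi)\big)\\
=\sum_{\substack{\Pi\in\prod(\psi_\C)\\ \Pi\circ\sigma\cong\Pi}}
b(\Pi)\sum_q(-1)^q\tr\big(t\sigma\mid H_q(\n\oplus\n,\Pi)\big).
\end{multline*}
\end{cor}

\begin{proof}
Suppose first that $t^2$ is strongly regular and that the eigenvalues of $t$ on
$\n$ have absolute value less than $1$. Evaluate Theorem \ref{main} at $g=t$.
Apply Osborne's formula \cite[Thm.~3.6]{HS} on the left, and its twisted form,
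proved by Bergeron and Clozel \cite[\S4]{BC}, on the right. The two denominators
agree, because
$$\det(1-t\sigma\mid\n\oplus\n)=\det(1-t^2\mid\n).$$
This gives the identity on a non-empty open set. Both sides are analytic in $t$,
so it holds everywhere.
\end{proof}

\end{document}
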